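\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\TT{{\mathbb T}}
\def\SS{{\mathbb S}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cX{{\mathcal X}}
\def\wM{\widetilde M}

\begin{document}

\title[Suspensions among codimension one Anosov flows]
{Characterization of suspensions among codimension one Anosov flows on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Anosov flow, Verjovsky conjecture, free homotopy, lozenge, Cannon--Thurston map.}
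\subjclass[2020]{Primary: 37D20; Secondary: 37C86, 20F67}

\begin{abstract}
Verjovsky conjectured that a codimension one Anosov flow on a closed manifold
of dimension $n\geq 4$ is always a suspension. Fenley, Mann and Potrie recently
found counterexamples. We prove that the conjecture has a single obstruction:
such a flow is orbit equivalent to a suspension if and only if no periodic orbit
is freely homotopic to the inverse of a periodic orbit. We deduce the conjecture
for volume preserving flows whose codimension one foliation is $C^{1+\alpha}$
for some $\alpha>1/(n-2)$, improving theorems of Ghys and Simi\'c. We also prove
a converse to the construction of Fenley, Mann and Potrie: in dimension
$n\geq4$, every skew flow comes from a sphere-filling curve in the boundary of
a hyperbolic group.
\end{abstract}

\maketitle

\section{Introduction}

An Anosov system has \textit{codimension one} if one of its strong foliations is
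one dimensional. For diffeomorphisms this assumption determines the dynamics:
Franks \cite{franks} and Newhouse \cite{newhouse} showed that they are all
conjugate to hyperbolic toral automorphisms. For flows it is no restriction in
dimension three, where examples abound. In dimension at least four, Verjovsky
\cite{verjovsky} proved that codimension one Anosov flows are transitive, a
result that Barbot and Maquera \cite{BM1} extended to actions of $\RR^k$. He also
raised what became known as the Verjovsky conjecture: these flows should all be
orbit equivalent to suspensions.

The conjecture was established by Plante \cite{plante} for solvable fundamental
groups (see also \cite{BM2}), and by Ghys \cite{ghys} for volume preserving flows
whose codimension one bundle is $C^2$. Simi\'c \cite{simic} weakened $C^2$ to
$C^{1+\alpha}$ for \textit{all} $\alpha<1$. Asaoka \cite{asaoka} showed that every
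such flow is orbit equivalent to a volume preserving one. However, the conjecture
is false: Fenley, Mann and Potrie \cite{FMP} have constructed Anosov flows on
circle bundles over hyperbolic $3$-manifolds, by means of the sphere-filling
curves of Cannon and Thurston \cite{CT}.

Two questions remain: ``which flows are suspensions, and what do the other ones
look like?'' Our main result answers the first one, with no assumption on the
manifold, the invariant measures or the regularity of the foliations.

\begin{theorem}
\label{thm:main}
Let $\phi$ be a codimension one Anosov flow on a closed connected manifold of
dimension $n\geq4$. Then exactly one of the following holds:
\begin{enumerate}
\item $\phi$ is orbit equivalent to the suspension of a hyperbolic toral automorphism;
\item some periodic orbit of $\phi$ is freely homotopic to the inverse of a periodic orbit.
\end{enumerate}
\end{theorem}

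Here a periodic orbit may be traversed several times. In dimension three, the
characterization of suspensions by the absence of free homotopies is a theorem of
Fenley \cite{fenley98}, whose proof relies on the orbit space being a plane.

Theorem~\ref{thm:main} reduces the Verjovsky conjecture, for any given class of
flows, to excluding one periodic configuration. As an application we obtain:

\begin{theorem}
\label{thm:regular}
Let $\phi$ be a $C^\infty$ volume preserving codimension one Anosov flow on a
closed connected manifold of dimension $n\geq4$. If its weak foliation of
codimension one is of class $C^{1+\alpha}$ for some $\alpha>\frac1{n-2}$, then
$\phi$ is orbit equivalent to the suspension of a hyperbolic toral automorphism.
\end{theorem}

We turn to the second question. Assume that the foliation of codimension one is
the weak stable one, and let $\cL$ be its leaf space in the universal covering.
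Borrowing a word from the three dimensional theory of Barbot \cite{barbot} and
Fenley \cite{fenley94}, we call $\phi$ \textit{skew} if $\cL$ is a line and no
lifted unstable leaf meets all the lifted stable leaves. The flows of \cite{FMP}
are skew. We show that all skew flows have the same structure.

\begin{theorem}
\label{thm:skew}
Let $\phi$ be a skew codimension one Anosov flow on a closed connected manifold
$M$ of dimension $n\geq4$, with orientable strong unstable foliation. Then:
\begin{enumerate}
\item the center of $\pi_1(M)$ is an infinite cyclic group $\langle\zeta\rangle$,
acting freely on $\cL$;
\item $\bar\Gamma=\pi_1(M)/\langle\zeta\rangle$ is word hyperbolic, and
$\partial\bar\Gamma$ is a sphere of dimension $n-2$;
\item there is a continuous, equivariant, finite-to-one map $f$ from the circle
$\cL/\langle\zeta\rangle$ onto $\partial\bar\Gamma$;
\item the orbit space of the lifted flow is $\pi_1(M)$-equivariantly homeomorphic to
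$$\{(t,\eta)\in\cL\times\partial\bar\Gamma;\ f(t)\neq\eta\}.$$
\end{enumerate}
\end{theorem}

This fails in dimension three, where skew flows exist on hyperbolic manifolds
\cite{fenley94}. In dimension four, together with the recently announced proof of
Cannon's conjecture \cite{cannon}, it shows that every skew flow is, up to finite
covering and orbit equivalence, given by the construction of \cite{FMP}
(Corollary~\ref{cor:four}). We do not obtain a complete classification: we do not
know whether a flow in dimension $n\geq4$ can be neither a suspension nor skew.

The hypothesis $n\geq4$ enters Theorems~\ref{thm:main} and~\ref{thm:skew} through
connectedness, in two ways.

\medskip
-- \textit{Shortest rays.} Every point is the origin of a positive unstable ray,
which crosses an interval of stable leaves. We consider the points whose ray is
the shortest among those issued from the same stable leaf. The key fact
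(Proposition~\ref{pro:short}) is that either every point or no point has this
property. Its proof ends with the observation, due to Verjovsky and also used in
\cite{BM1}, that a periodic orbit does not disconnect its stable leaf. When there
is no shortest ray, unstable holonomy breaks down at a uniform rate at every
scale, and a recurrence argument produces the free homotopy.

\medskip
-- \textit{Monotone limits.} For a skew flow, the stable leaves share a sphere at
infinity, which is the image of a circle. Limits of homeomorphisms of the circle
are monotone, so they have only countably many discontinuities. As a countable set
does not disconnect a sphere of dimension at least two, this forces the
fundamental group to act on the sphere like a convergence group.

\medskip
Section~\ref{sec:preli} fixes the notations and recalls the known results that we
use, and \S~\ref{sec:examples} describes the examples. Shortest rays are studied
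in \S~\ref{sec:short}. Theorems~\ref{thm:main}, \ref{thm:regular}
and~\ref{thm:skew} are proved in \S~\ref{sec:main}, \S~\ref{sec:regular} and
\S~\ref{sec:skew} respectively. In \S~\ref{sec:conclusion} we discuss what is left open.

\section{Preliminaries}
\label{sec:preli}

\subsection{Definitions and notations}
Throughout, $M$ is a closed connected manifold of dimension $n=d+2$ with $d\geq2$,
and $\phi$ is an Anosov flow on $M$, generated by a vector field $X$, with splitting
$$TM=E^{ss}\oplus\RR X\oplus E^{uu},\qquad \dim E^{ss}=d,\quad \dim E^{uu}=1.$$
We take $\phi$ of class $C^\infty$; by structural stability this is no restriction
in Theorems~\ref{thm:main} and~\ref{thm:skew}. Averaging a Riemannian metric over a
long interval of time, we get a smooth metric for which, for some $\lambda>0$ and
all $t\geq0$,
$$\|D\phi^t|_{E^{ss}}\|\leq e^{-\lambda t},\qquad
J_t(x):=\|D\phi^t|_{E^{uu}_x}\|\geq e^{\lambda t}.$$
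We assume that $E^{uu}$ is oriented (see Remark~\ref{rk:cover}), and denote by
$u^r$ the flow which runs along the strong unstable leaves at unit speed.

We work in the universal covering $\wM$, with deck group $\Gamma=\pi_1(M)$, and we
keep the same names for the lifted objects. The strong stable leaf of $x$ is
$W^{ss}(x)$, and $W^{ss}_R(x)$ is the closed ball of radius $R$ about $x$ in it.
A \textit{stable leaf}, or an \textit{unstable leaf}, is a weak one. The stable
leaf of $x$ is $F(x)$. The space of orbits in $\wM$ is $Q$, the orbit of $x$ is
$\theta(x)\in Q$, and the image in $Q$ of a stable leaf $F$ is $\bar F$.

\subsection{The orbit space and the leaf space}
The following facts go back to Verjovsky. Proofs are given in
\cite[Theorem 1 and \S~4.3]{BM1}.

\begin{theorem}
\label{thm:known}
The flow $\phi$ is transitive on $M$; hence the periodic orbits, and every weak
stable or unstable leaf, are dense in $M$. The space $Q$ is homeomorphic to
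$\RR^{d+1}$, and $\wM\to Q$ is a principal $\RR$-bundle. In $Q$, stable leaves are
closed copies of $\RR^d$, unstable leaves are closed lines, and a stable leaf meets
an unstable leaf at most once. Each strong leaf projects homeomorphically onto the
corresponding leaf of $Q$.
\end{theorem}

Let $\cL$ be the space of stable leaves in $\wM$. It is an oriented $1$-manifold,
possibly non-Hausdorff, on which $\Gamma$ acts minimally. The map
$r\mapsto F(u^rx)$ is a homeomorphism from $\RR$ onto an open interval
$I(x)\subset\cL$, which depends only on the unstable leaf of $x$. The images
$I^+(x)$ of $[0,+\infty)$ and $I^-(x)$ of $(-\infty,0]$ depend only on $\theta(x)$.

We write $F<G$ if $F=F(x)$ and $G=F(u^rx)$ for some $x$ and some $r>0$. Stable
leaves disconnect $\wM$, so the segment $[F,G]=\{F(u^sx);\ 0\leq s\leq r\}$
consists of $F$, $G$ and the leaves separating them. In particular it does not
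depend on $x$, and any $I(y)$ which contains $F$ and $G$ contains $[F,G]$, with the
same order.

\begin{remark}
\label{rk:uniform}
We will use the following consequences of the local product structure and of the
compactness of $M$.
\begin{enumerate}
\item The condition $F(y)\in I(x)$ is open in $(x,y)$, and the number $r$ such that
$u^rx\in F(y)$ is continuous.
\item There is $\delta>0$ with two properties. If $x$ and $y$ are $\delta$-close,
then $F(y)=F(u^rx)$ with $|r|\leq1$. If $y\in W^{ss}_1(x)$ and $|r|\leq\delta$,
then $F(u^rx)\in I(y)$.
\item A stable leaf meets a small product box of $\wM$ in at most one plaque.
Hence two points of a stable leaf which are sufficiently close in $\wM$ are close
in the leaf. Also, a path in a stable leaf whose diameter in $\wM$ is bounded has
bounded diameter in the leaf, since it is covered by a bounded number of plaques.
\end{enumerate}
\end{remark}

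\begin{remark}
\label{rk:periodic}
Suppose that $\gamma\in\Gamma\setminus\{1\}$ preserves a stable leaf $F$. Then it
preserves exactly one orbit $\theta(p)$ in $F$, and $\gamma p=\phi^Tp$ with
$T\neq0$. If $T>0$, then in $Q$ the element $\gamma$ contracts the unstable leaf of
$\theta(p)$ to $\theta(p)$, and $\gamma^{-1}$ contracts $\bar F$ to $\theta(p)$. In
particular, the fixed points of $\gamma$ in $\cL$ are isolated.
\end{remark}

\subsection{Splitting flows and lozenges}
The flow is \textit{splitting} if $I(x)=\cL$ for every $x$. The next theorem is due
to Solodov and Plante. We refer to \cite{BM2} for the existence of a global
cross-section; the rest is the Franks--Newhouse theorem.

\begin{theorem}
\label{thm:splitting}
A splitting codimension one Anosov flow is orbit equivalent to the suspension of a
hyperbolic toral automorphism.
\end{theorem}

The following notion is adapted from \cite{fenley94}.

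\begin{definition}
\label{def:lozenge}
A \textit{periodic lozenge} is a triple $(p,q,\gamma)\in\wM\times\wM\times\Gamma$
such that $F(p)<F(q)$,
$$I^+(p)=[F(p),F(q)),\qquad I^-(q)=(F(p),F(q)],$$
and $\gamma p=\phi^{T}p$, $\gamma q=\phi^{-T'}q$ for some $T,T'>0$.
\end{definition}

The orbits of $p$ and $q$ then project to periodic orbits as in item (2) of
Theorem~\ref{thm:main}.

\begin{remark}
\label{rk:cover}
Being splitting is a property of the lifted flow, and free homotopies project under
coverings. So in the proofs of Theorems~\ref{thm:main} and~\ref{thm:regular} we may
indeed pass to a double covering and orient $E^{uu}$.
\end{remark}

\section{Examples}
\label{sec:examples}

\begin{example}
\label{ex:suspension}
Take a hyperbolic automorphism of $\TT^{d+1}$ with exactly one eigenvalue outside
the unit disc. Its suspension is a splitting flow. The cohomology class of the
fibration over the circle is positive on all periodic orbits, so the two
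alternatives of Theorem~\ref{thm:main} exclude each other.
\end{example}

\begin{example}[\cite{FMP}]
\label{ex:CT}
Let $N$ be a closed hyperbolic manifold of dimension $d+1$. Suppose that $\pi_1(N)$
acts minimally on $\SS^1$, and that $f:\SS^1\to\partial\HH^{d+1}$ is continuous and
equivariant. On each leaf $\HH^{d+1}\times\{t\}$ of $\HH^{d+1}\times\SS^1$, consider
the unit speed flow along the geodesics ending at $f(t)$. It descends to a
topological Anosov flow on a circle bundle over $N$. For $d=2$, such maps $f$ are
provided by quasigeodesic pseudo-Anosov flows on $N$, and the resulting flows are
orbit equivalent to smooth Anosov flows.

Lifting $f$ to $\RR$, the orbit space is the complement of the graph of $f$ in
$\RR\times\partial\HH^{d+1}$. The stable leaves are its horizontal slices, and the
unstable leaves are the components of its vertical slices. Since $f$ is onto, the
flow is skew.
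\end{example}

\section{Shortest unstable rays}
\label{sec:short}

\begin{definition}
Let $Y^+$ be the set of points $x\in\wM$ such that $I^+(x)\subset I^+(y)$ for every
$y\in F(x)$. Define $Y^-$ in the same way, with $I^-$ in place of $I^+$.
\end{definition}

\begin{proposition}
\label{pro:short}
Each of the sets $Y^+$, $Y^-$ is either empty or equal to $\wM$.
\end{proposition}

\begin{proof}
We treat $Y=Y^+$. It is invariant under $\phi$ and $\Gamma$.

\medskip
\textbf{Claim 1.} \textit{$Y$ is closed.}
If $x\notin Y$, there are $y\in F(x)$ and $G\in I^+(x)$ with $G\notin I(y)$. For $x'$
near $x$, we still have $G\in I^+(x')$, and the unstable leaf of $y$ meets $F(x')$.
Hence $x'\notin Y$.

\medskip
Write $x\sim x'$ if $I^+(u^rx)=I^+(u^{r'}x')$ for some $r,r'$. This is an equivalence
relation. Two equivalent points of the same stable leaf have the same $I^+$, by
uniqueness of segments. Therefore:
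\begin{equation}
\label{eq:slide}
\text{if } w\in Y,\ x\sim w \text{ and } u^rx\in F(w), \text{ then } u^rx\in Y.
\end{equation}

\textbf{Claim 2.} \textit{Two points $x,x'$ of $Y$ which are $\delta$-close are equivalent.}
Say $F(x)\leq F(x')$. Let $w=u^rx\in F(x')$ and $w'=u^{r'}x'\in F(x)$. Since
$x'\in Y$, we have $I^+(x')\subset I^+(w)$. Since $x\in Y$, we have
$I^+(x)\subset I^+(w')$; removing the common initial part $[F(x),F(x'))$ gives
$I^+(w)\subset I^+(x')$. So $I^+(w)=I^+(x')$.

\medskip
Let $Y_0=\{x\in Y;\ u^rx\notin Y\text{ for all }r>0\}$. It is also invariant under
$\phi$ and $\Gamma$.

\medskip
\textbf{Claim 3.} \textit{$Y_0$ projects in $M$ onto a finite union of periodic orbits.}
Suppose that $x$ and $w=u^rx$ are in $Y$, with $r>0$. If $x'\in Y$ is near $x$, then
$x'\sim x\sim w$, and $u^{r'}x'\in F(w)$ for some $r'$ near $r$. By
\eqref{eq:slide},
\begin{equation}
\label{eq:open}
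u^{r'}x'\in Y.
\end{equation}
Thus $Y_0$ is closed. If $x,x'\in Y_0$ are $\delta$-close, then $F(x)<F(x')$ is
impossible by Claim 2 and \eqref{eq:slide}, and so is $F(x')<F(x)$. Hence they lie in
the same stable plaque. The projection of $Y_0$ is therefore a compact invariant set
covered by finitely many, say $m$, stable plaques. Applying $\phi^t$ with
$t\to+\infty$, we see that it lies arbitrarily close to a union of $m$ orbit segments
of bounded length. In the limit it is contained in $m$ compact orbit segments. As it is
invariant, the claim follows.

\medskip
\textbf{Claim 4.} \textit{$Y_0$ is empty.}
Suppose that $p\in Y_0$, and put $F=F(p)$, $\theta_0=\theta(p)$. By Claim 3 there is
$\gamma\in\Gamma$ which contracts $\bar F$ to $\theta_0$. Any $y\in Y\cap F$ satisfies
$I^+(y)=I^+(p)$, so it lies in $Y_0$ by \eqref{eq:slide}. Its orbit is then periodic in
$M$, hence equal to $\theta_0$.

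Consequently, for $\theta\in\bar F\setminus\{\theta_0\}$, the ray $I^+(\theta)$
strictly contains $I^+(p)$. Let $G(\theta)$ be the first element of
$I^+(\theta)\setminus I^+(p)$, so that $I^+(p)=[F,G(\theta))$. For $\theta'$ near
$\theta$, the ray $I^+(\theta')$ contains $G(\theta)$, and so $G(\theta')=G(\theta)$.
Since $d\geq2$, the set $\bar F\setminus\{\theta_0\}$ is connected. Hence
$G(\theta)=G$ is constant, and $\gamma G=G$. Let $\theta_1\in\bar G$ be the fixed point
of $\gamma$. The element $\gamma$ pushes the points of $(F,G)$ towards $G$. By
Remark~\ref{rk:periodic}, $\gamma^{-1}$ contracts $\bar G$ to $\theta_1$, and
$I^-(\theta_1)=(F,G]$.

Unstable holonomy is an open embedding $h:\bar F\setminus\{\theta_0\}\to\bar G$. It
commutes with $\gamma$, so it avoids $\theta_1$. The quotients of
$\bar F\setminus\{\theta_0\}$ and $\bar G\setminus\{\theta_1\}$ by $\gamma$ are compact
and connected, so the image of $h$ is $\bar G\setminus\{\theta_1\}$.

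Choose $H\in(F,G)$. By what precedes, the unstable holonomies $h_0:\bar F\to\bar H$ and
$h_1:\bar G\to\bar H$ are everywhere defined, and $h_1\circ h=h_0$. Let
$\Delta\subset\bar F\setminus\{\theta_0\}$ be a compact set meeting every
$\gamma$-orbit there. The sets
$$B_0=\{\theta_0\}\cup\bigcup_{k\geq0}\gamma^k\Delta,\qquad
B_1=\{\theta_1\}\cup\bigcup_{k\leq0}\gamma^kh(\Delta)$$
are compact, and $h_0(B_0)\cup h_1(B_1)=h_0(\bar F)\cup h_1(\bar G)$. This is a
nonempty compact open subset of $\bar H\approx\RR^d$, which is absurd.

\medskip
\textbf{Conclusion.} Assume $Y\neq\emptyset$. By Claim 4, \eqref{eq:open} and
compactness, there is $R$ such that every $x\in Y$ has $u^rx\in Y$ for some
$r\in(0,R]$. Applying this to $\phi^tx$ and flowing back, we can take $r>0$ arbitrarily
small. So, for $x\in Y$, every point of the closed set $\{r\geq0;\ u^rx\in Y\}$ is
accumulated from the right, and this set is $[0,+\infty)$. Passing to a limit, $Y$
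contains a whole strong unstable leaf, hence a weak one. The $\Gamma$-orbit of this leaf
is dense, so $Y=\wM$.
\end{proof}

\begin{corollary}
\label{cor:cut}
Suppose that $\phi$ is not splitting. Then, after possibly reversing the orientation of
$E^{uu}$, there is $T>0$ such that for every $x\in\wM$ there is $y\in W^{ss}_{1/2}(x)$
with $F(u^Tx)\notin I(y)$.
\end{corollary}

\begin{proof}
If $Y^+=Y^-=\wM$, then $I(x)$ is constant along stable leaves as well as along unstable
leaves. It is then constant, and $\phi$ is splitting. So we may assume $Y^+=\emptyset$.

For each $x$ there are $y\in W^{ss}(x)$ and $G\in I^+(x)$ with $G\notin I(y)$. As in
Claim 1, the leaf $G$ and the unstable leaf of $y$ serve for all points near $x$. Note
that if $F(u^rx)\notin I(y)$ with $r>0$, the same holds for all larger $r$. By
compactness there are $R$ and $T_0$ such that every $x$ has some $y\in W^{ss}_R(x)$ with
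$F(u^{T_0}x)\notin I(y)$. Apply this to $\phi^{-t}x$, where $Re^{-\lambda t}\leq1/2$, and
take $T=T_0\max J_t$.
\end{proof}

\section{Non-splitting flows have periodic lozenges}
\label{sec:main}

By Theorem~\ref{thm:splitting} and Example~\ref{ex:suspension}, Theorem~\ref{thm:main}
follows from:

\begin{theorem}
\label{thm:lozenge}
If $\phi$ is not splitting, then it has a periodic lozenge.
\end{theorem}

In this section $\phi$ is not splitting, and $T$ is given by Corollary~\ref{cor:cut}. Fix
$\tau>0$ with $e^{-\lambda\tau}\leq1/2$, and let $A$ be a Lipschitz constant for
$\phi^{-\tau}$.

\subsection{A stable leaf which follows a negative half-orbit}

\begin{lemma}
\label{le:strip}
There are a constant $A'$ and a sequence $(z_k,x_k,w_k)_{k\geq0}$ of triples of points of
$\wM$ such that, for every $k$:
\begin{enumerate}
\item $z_{k+1}=\phi^{-\tau}z_k$ and $x_k\in W^{ss}_A(z_k)$;
\item $w_k=u^{r_k}x_k$ with $\delta\leq r_k\leq T$;
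\item $w_k$ and $w_{k+1}$ lie in the same stable leaf, at distance at most $A'$ in this leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:cut} there are leaves $F<G$ such that the closed $\phi$-invariant set
$$K=\{y\in F;\ G\notin I(y)\}$$
is neither empty nor equal to $F$. For $x\in F\setminus K$, let $r(x)>0$ be defined by
$u^{r(x)}x\in G$. Let $\kappa(x)$ be the distance in $W^{ss}(x)$ from $x$ to
$K\cap W^{ss}(x)$. Corollary~\ref{cor:cut} and Remark~\ref{rk:uniform}(2) give
\begin{equation}
\label{eq:whitney}
\kappa(x)\geq1\ \Longrightarrow\ r(x)\leq T,\qquad\qquad
\kappa(x)\leq1\ \Longrightarrow\ r(x)\geq\delta .
\end{equation}

The function $\kappa$ grows exponentially along negative half-orbits, so there is $x_0$
with $\kappa(x_0)=1$. Given $x_k$ with $\kappa(x_k)=1$, we have
$2\leq\kappa(\phi^{-\tau}x_k)\leq A$. Follow a shortest strong stable path from
$\phi^{-\tau}x_k$ to $K$, and stop at the point $x_{k+1}$ where $\kappa=1$. Put
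$w_k=u^{r(x_k)}x_k\in G$. Then (2) follows from \eqref{eq:whitney}.

The points $x_k$ and $x_{k+1}$ are joined by a path of bounded length along which
$\kappa\geq1$. Its image by $x\mapsto u^{r(x)}x$ is a path in $G$ from $w_k$ to $w_{k+1}$,
whose diameter in $\wM$ is bounded by \eqref{eq:whitney}. So (3) follows from
Remark~\ref{rk:uniform}(3).

Finally, for $j\geq0$ the points $\phi^{j\tau}x_{k+j}$ lie in $W^{ss}(x_k)$, and the one
of index $j$ is within $2^{-j-1}A$ of the next. They converge to a point
$z_k\in W^{ss}_A(x_k)$, and $z_k=\phi^\tau z_{k+1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lozenge}}
Let $\cX$ be the space of all sequences satisfying (1)--(3) of Lemma~\ref{le:strip}, with
the product topology. These conditions are closed, so $\cX/\Gamma$ is a nonempty compact
metrizable space. The shift acts continuously on it, and therefore has a recurrent point.
In other words, we may choose the sequence so that, for some $m_j\to+\infty$ and
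$\gamma_j\in\Gamma$,
$$\gamma_jz_{m_j}\to z_0,\qquad \gamma_jw_{m_j}\to w_0 .$$
Put $F=F(z_0)$ and $G=F(w_0)$. Then $F<G$ in the interval $I=I(x_0)$. All the $w_k$ lie in
$G$, so $\gamma_jG$ belongs to $I$ for large $j$, and tends to $G$.

\medskip
\textbf{Claim.} \textit{There are $\gamma\in\Gamma$, a point $z$, a leaf $G'$ and an
arbitrarily large time $s$ such that $z$ and $\gamma\phi^{-s}z$ are arbitrarily close to
$z_0$, the leaves $G'$ and $\gamma G'$ are arbitrarily close to $G$ in $I$, and
$G'\leq\gamma G'$.}

If $\gamma_jG\geq G$ for infinitely many $j$, take $\gamma=\gamma_j$, $z=z_0$, $G'=G$ and
$s=m_j\tau$. Otherwise choose $i$ large, and then $j$ much larger, so that
$\gamma_iG<\gamma_jG<G$. Take $\gamma=\gamma_j\gamma_i^{-1}$, $z=\gamma_iz_{m_i}$,
$G'=\gamma_iG$ and $s=(m_j-m_i)\tau$. This proves the claim.

\medskip
By the Anosov closing lemma, there are $p$ close to $z_0$ and $s'>0$ with
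$\gamma p=\phi^{s'}p$. The leaf $F(p)$ is close to $F$ in $I$, so $F(p)<G'\leq\gamma G'$.
Hence $\gamma^{-1}$ maps the segment $[F(p),G']$ into itself. By Remark~\ref{rk:periodic},
$F(p)$ is a repelling fixed point of this map. So $\gamma^{-1}$ has a first fixed point $H$
in $(F(p),G']$, and it pushes the points of $(F(p),H)$ towards $H$. Let $q$ be a point of the
$\gamma$-invariant orbit in $H$. Using Remark~\ref{rk:periodic} again, we get
$\gamma q=\phi^{-s''}q$ with $s''>0$, as well as $I^+(p)=[F(p),H)$ and $I^-(q)=(F(p),H]$.
Thus $(p,q,\gamma)$ is a periodic lozenge. \qed

\section{Flows with regular stable foliation are suspensions}
\label{sec:regular}

In this section $\phi$ satisfies the hypotheses of Theorem~\ref{thm:regular}, with
$1/d<\alpha\leq1$. We construct a subfoliation of the stable foliation along which the
holonomy is affine, and we show that it is incompatible with a periodic lozenge.

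\subsection{Affine structures along unstable leaves}
By \cite[\S~4.1]{BM1}, the strong unstable leaves carry $\phi$-invariant affine structures,
which are complete. They are given by a continuous function $\omega$ on $M$: the function
$$\xi_x(r)=\int_0^r\exp\Big(\int_0^s\omega(u^\sigma x)\,d\sigma\Big)ds$$
is an affine coordinate of the point $u^rx$, and it maps $\RR$ onto $\RR$. If $U$ denotes the
generator of $u$, invariance reads
\begin{equation}
\label{eq:omega}
\omega(\phi^tx)=J_t(x)^{-1}\omega(x)+(U\log J_{-t})(\phi^tx).
\end{equation}

\begin{lemma}
\label{le:C1}
The vector field $U$ and the function $\omega$ are of class $C^1$.
\end{lemma}

\begin{proof}
Since the volume is preserved, the Jacobian of $\phi^t$ along $E^{ss}$ is comparable to
$J_t^{-1}$. It is a product of $d\geq2$ singular values, each at most $e^{-\lambda t}$. Hence
$\|(D_x\phi^t)^{-1}\|\leq Ce^{-\lambda t}J_t(x)$. The $C^1$ section theorem \cite[\S~3]{HPS}
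then says the following, for $t$ large: if a $C^1$ bundle map over $\phi^t$ contracts the fiber
over $x$ by a factor $O(J_t(x)^{-1})$, its invariant section is $C^1$. We apply this three times.

First, it applies to the graph transform defining $E^{uu}$, so $U$ is $C^1$; this is classical.
Next, the curvature vector $V=\nabla_UU$ satisfies
$$V(\phi^tx)=J_t(x)^{-2}P\big(D\phi^t(V(x))+\nabla D\phi^t(U(x),U(x))\big),$$
where $P$ is the projection onto $U^\perp$. The norm of $P\circ D\phi^t$ is bounded, so $V$ is
$C^1$. Finally, $U\log J_{-t}$ is a smooth function of the point, $U$ and $V$. So it is $C^1$,
and so is $\omega$ by \eqref{eq:omega}.
\end{proof}

Each interval $I(x)$ inherits an affine structure. Let $c_x:\RR\to I(x)$ be the affine
parametrization defined by $c_x(\xi_x(r))=F(u^rx)$. We have
$c_{\phi^tx}(a)=c_x(a/J_t(x))$. So, as $y$ runs through the unstable leaf of $x$, the map $c_y$
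runs exactly once through the increasing affine parametrizations of $I(x)$. We obtain a
continuous right action on $\wM$ of the group of increasing affine maps of $\RR$, preserving
each unstable leaf, and defined by
$$c_{x\cdot g}=c_x\circ g .$$
It commutes with $\Gamma$. Hence $g$ moves points by a bounded distance, which tends to $0$ as
$g$ tends to the identity. The homotheties $a\mapsto e^{-t}a$ act as a flow $\psi^t$, which is a
$C^1$ time change of $\phi^t$.

\subsection{A foliation with affine holonomy}
Given stable leaves $F_0\neq F_1$ and $F_2$, consider the \textit{ratio}
$$\rho(x)=\frac{c_x^{-1}(F_2)-c_x^{-1}(F_0)}{c_x^{-1}(F_1)-c_x^{-1}(F_0)},$$
defined on the open set where $I(x)$ contains the three leaves. It is constant on unstable
leaves, and it is $C^1$ by Lemma~\ref{le:C1}. For $\theta\in Q$, let $N(\theta)$ be the space of
vectors tangent to the stable leaf at $\theta$ which are killed by the differentials of all the
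ratios defined at $\theta$. Taking common kernels in this way is the method of matching functions
of Gogolev and Rodriguez Hertz \cite{GRH}.

\begin{lemma}
\label{le:foliation}
The field $N$ is tangent to a foliation $\cN$ of $Q$ of positive dimension, invariant under
$\Gamma$ and under unstable holonomy. Along a leaf of $\cN$, the interval $I(\theta)$ and its
affine structure are constant.
\end{lemma}

\begin{proof}
The field $N$ is invariant under $\Gamma$ and under unstable holonomy, which is $C^1$. Its
dimension is upper semicontinuous. As unstable leaves are dense in $M$, this dimension is a
constant $e$. Near any point, choose $d-e$ ratios with independent differentials. Their common
level sets in the stable leaves are the plaques of a foliation $\cN$ tangent to $N$, along which
every ratio is locally constant.

Consider a small plaque, and leaves $F_0\neq F_1$ met by all the unstable leaves through it. For
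$a\in\RR$ and $\theta$ in the plaque, completeness provides a unique $F_2\in I(\theta)$ whose ratio
is $a$. This leaf is a locally constant function of $\theta$, hence is constant. This proves the
last assertion.

It remains to see that $e\geq1$. Fix $x$, let $t$ be large, and put $x_t=\phi^{-t}x$ and
$J=J_t(x_t)$. By bounded distortion, the volume of $\phi^t(W^{ss}_1(x_t))$ in $W^{ss}(x)$ is
comparable to $J^{-1}$. So this set contains a point $y_t$ at distance at least $C^{-1}J^{-1/d}$
from $x$. Of course $y_t\to x$.

Let $\rho$ be a ratio defined at $x$. Its three leaves have coordinates $O(J^{-1})$ in the
parametrization $c_{x_t}$. For $y\in W^{ss}_1(x_t)$, the maps $c_y^{-1}\circ c_{x_t}$ are stable
holonomies. Near $0$ they are uniformly $C^{1+\alpha}$, with derivative bounded from below.
Therefore
$$|\rho(y_t)-\rho(x)|=O(J^{-\alpha})=o(J^{-1/d}).$$
Any limit of the direction from $x$ to $y_t$ is thus killed by $d\rho$. This direction does not
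depend on $\rho$, so $e\geq1$.
\end{proof}

For $x\in\wM$, put
$$\Sigma(x)=\{y;\ \theta(y)\in\cN(\theta(x)),\ c_y=c_x\}\subset F(x).$$
By Lemma~\ref{le:foliation}, these sets are the leaves of a continuous $\Gamma$-invariant foliation
of $\wM$, they project homeomorphically onto the leaves of $\cN$, and
$\Sigma(x)\cdot g=\Sigma(x\cdot g)$. We denote by $d_s$ the distance in stable leaves.

\begin{lemma}
\label{le:parallel}
The foliation $\Sigma$ has the following properties.
\begin{enumerate}
\item There is $\epsilon_0>0$ such that, if $y\in\Sigma(x)$ and $d_s(x,y)\leq\epsilon_0$, then $x$
and $y$ are joined in $\Sigma(x)$ by a path of diameter at most $1$.
\item For every $\epsilon>0$ there is $\eta>0$ such that, if $y\in F(x)$ and $d_s(x,y)\leq\eta$, then
every point of $\Sigma(x)$ is at $d_s$-distance at most $\epsilon$ from a point of $\Sigma(y)$.
\item There is $\mu>0$ such that, if $y\in\Sigma(x)$ and $d_s(x,y)\leq C$, then
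$d_s(\psi^tx,\psi^ty)\leq C'e^{-\mu t}$ for $t\geq0$, where $C'$ depends only on $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Plaques are locally defined by finitely many ratios. By compactness, there are $B$ and $\epsilon_0$
such that, for $y\in F(x)$ with $d_s(x,y)\leq\epsilon_0$, the number
$$D(x,y)=\max_{|a|\leq B}|c_y^{-1}\circ c_x(a)-a|$$
is defined, is continuous, and vanishes only if $x$ and $y$ lie in a common small plaque of $\Sigma$.
This gives (1).

For (2), we may assume $\epsilon\leq\epsilon_0$. By compactness there is $\eta'>0$ such that, if
$d_s(x,y)\leq\epsilon$ and $D(x,y)\leq\eta'$, then $\Sigma(y)$ has a point within $\epsilon/2$ of $x$.
Choose $\eta\leq\epsilon/2$ so that $d_s(x,y)\leq\eta$ implies $D(x,y)\leq\eta'$. Now $D$ depends only
on $c_x$ and $c_y$, so it does not change when $x$ and $y$ move in their leaves of $\Sigma$. Hence, if
$x'\in\Sigma(x)$ is within $\epsilon/2$ of a point of $\Sigma(y)$, so is every point of $\Sigma(x)$
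within $\epsilon/2$ of $x'$. We conclude by connectedness.

For (3), since $\psi$ is a time change of $\phi$, there is a bounded $\sigma$ such that
$d_s(\psi^{t+\sigma}x,\psi^ty)\leq C'e^{-\mu t}$. The map $c_{\psi^{t+\sigma}x}^{-1}\circ c_{\psi^ty}$
then tends to the identity near $0$. But it is the homothety of ratio $e^\sigma$. So $\sigma=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regular}}
By Theorems~\ref{thm:splitting} and~\ref{thm:lozenge}, it is enough to show that there is no periodic
lozenge. Suppose that $(p,q,\gamma)$ is one, and write $\gamma p=\psi^ap$ and $\gamma q=\psi^{-b}q$ with
$a,b>0$. The map $f_p=\gamma^{-1}\psi^a$ is a contraction of $\Sigma(p)$, while
$f_q=\gamma^{-1}\psi^{-b}$ is an expansion of $\Sigma(q)$. We will see that they are conjugate up to a
bounded error, which is absurd.

Fix $\epsilon$ so small that two points of a stable leaf which are $3\epsilon$-close in $\wM$ satisfy
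$d_s\leq\epsilon_0$. Let $\eta$ be given by Lemma~\ref{le:parallel}(2). Choose a path
$(x_s)_{s\in[0,1]}$ in the unstable leaf of $p$, with $F(x_s)\in(F(p),F(q))$ and $x_1=\gamma x_0$. Let
$y_s$ be the point where $W^{ss}(x_s)$ meets the unstable leaf of $q$. Then $y_1=\gamma y_0$. Pushing both
paths by $\phi$ for a long time, we may assume that $d_s(x_s,y_s)\leq\eta$ for all $s$. Write
$x_s=p\cdot g_s$ and $y_s=q\cdot h_s$.

Call $p'\in\Sigma(p)$ an \textit{$s$-partner} of $q'\in\Sigma(q)$ if $p'\cdot g_s$ and $q'\cdot h_s$ are
$\epsilon$-close in $F(x_s)$. By Lemma~\ref{le:parallel}(2), every $q'$ has an $s$-partner for every $s$.

\medskip
\textbf{Claim 1.} \textit{There is $C$ such that a $0$-partner and a $1$-partner of the same point $q'$ are
at distance at most $C$ in $F(p)$.}
Let $p'$ be an $s$-partner and $p''$ an $s'$-partner of $q'$. If $|s-s'|$ is smaller than a constant
independent of $q'$, then $p'\cdot g_s$ and $p''\cdot g_s$ are $3\epsilon$-close in $\wM$. Both lie in
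$\Sigma(x_s)$, so they are joined there by a path of diameter at most $1$. Its image by $g_s^{-1}$ joins
$p'$ to $p''$ in $F(p)$, and has bounded diameter in $\wM$. By Remark~\ref{rk:uniform}(3), $d_s(p',p'')$ is
bounded. The claim follows by subdividing $[0,1]$.

\medskip
\textbf{Claim 2.} \textit{If $p'$ is a $1$-partner of $q'$, then $f_p(p')$ is a $0$-partner of $f_q(q')$.}
We have $p\cdot g_1g_0^{-1}=\gamma p=\psi^ap$, so $g_1g_0^{-1}$ acts as $\psi^a$. Hence
$f_p(p')\cdot g_0=\gamma^{-1}(p'\cdot g_1)$. In the same way,
$f_q(q')\cdot h_0=\gamma^{-1}(q'\cdot h_1)$.

\medskip
\textbf{Conclusion.} Since $\cN$ has positive dimension, there is $q_0\neq q$ in $\Sigma(q)$. Put
$q_k=f_q^k(q_0)$. Its orbit is $\gamma^{-k}\theta(q_0)$, so $q_k$ leaves every compact subset of $\wM$. By
the two claims, we can choose $0$-partners $p_k$ of $q_k$ such that $p_{k+1}=f_p(p'_k)$, with
$p'_k\in\Sigma(p)$ and $d_s(p_k,p'_k)\leq C$. Lemma~\ref{le:parallel}(3) gives
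$$d_s(p_k,f_p^k(p_0))\leq C'\sum_{j\geq1}e^{-\mu aj},$$
and $f_p^k(p_0)\to p$. So the sequence $p_k$ is bounded. As $q_k$ stays at bounded distance from $p_k$, we
have a contradiction. \qed

\section{Skew flows come from Cannon--Thurston maps}
\label{sec:skew}

In this section $\phi$ is skew. We identify $\cL$ with $\RR$, we write $F_t$ for the leaf $t$, and we put
$I(\theta)=(a(\theta),b(\theta))$.

\subsection{The sphere at infinity}
The first steps follow the three dimensional theory, in particular Thurston's construction of a universal
circle for slitherings \cite{thurston}.

\begin{lemma}
\label{le:Z}
There is an increasing homeomorphism $Z$ of $\RR$ which commutes with $\Gamma$ and satisfies $Z(t)>t$ for
all $t$.
\end{lemma}

\begin{proof}
The closed sets $\{b\leq m\}$ and $\{a\geq-m\}$, for $m\in\ZZ$, cover $Q$. By Baire's theorem one of them has
nonempty interior. Reversing the orientation if necessary (and inverting $Z$ at the end), we may assume that
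$b$ is bounded on some open set. The set where $b$ is locally bounded is open, $\Gamma$-invariant and
saturated by unstable leaves. So it is all of $Q$. Put
$$Z(t)=\sup\{b(\theta);\ \theta\in\bar F_t\}>t.$$
This function commutes with $\Gamma$. It is nondecreasing: if $t<t'$, an unstable leaf through $F_t$ either
has $b\leq t'$ or meets $F_{t'}$.

Suppose that $t$ is fixed by some $\gamma\neq1$. If $\theta$ is a fixed point of $\gamma$ in $Q$, then
$b(\theta)$ is fixed by $\gamma$ as well. So the fixed points of $\gamma$ in $\RR$, which form a closed discrete
set, are not bounded from above. One of them bounds $b$ on a compact set meeting all the $\gamma$-orbits in
$\bar F_t$, hence on all of $\bar F_t$. Thus $Z(t)$ is finite. Such $t$ are dense, so $Z$ is finite everywhere.

The set where $Z$ is locally constant is open, invariant and different from $\RR$. By minimality it is empty.
The image of $Z$ is invariant, hence dense. So $Z$ is a homeomorphism.
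\end{proof}

\begin{lemma}
\label{le:gromov}
The stable leaves are uniformly Gromov hyperbolic, and the orbits are uniform quasigeodesics in them. All the
orbits in a leaf $F$ have the same positive endpoint in $\partial F$, and the negative endpoint defines a
homeomorphism from $\bar F$ onto the complement of this point. In particular $\partial F$ is a $d$-sphere.
\end{lemma}

\begin{proof}
This is well known, and we only recall the reason. Let $\sigma:F\to\RR$ be constant on strong stable leaves,
with $\sigma\circ\phi^t=\sigma+t$. It is uniformly Lipschitz, so orbits are quasigeodesics. Join two points of
$F$ by following their positive half-orbits up to the first common level of $\sigma$ where they are at strong
stable distance at most $1$, and by connecting them there. Since strong stable distances decay exponentially,
the triangles formed by these paths are uniformly thin. The path joining two nearby points has bounded
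diameter. By the criterion of \cite[Proposition 3.1]{bowditch14}, these two properties imply that $F$ is
hyperbolic and that the paths are uniformly close to geodesics. The description of $\partial F$ follows from
their shape.
\end{proof}

Since $\cL$ is Hausdorff, the stable leaves are uniformly properly embedded: two points of a leaf which are at
bounded distance in $\wM$ are at bounded distance in the leaf. Indeed, up to $\Gamma$, a sequence of such pairs
accumulates on a pair lying in a single leaf, and a path joining the limit points lifts to the nearby leaves
(see Remark~\ref{rk:uniform}(3)).

The distance from $x$ to the leaf $Z^{\pm k}(F(x))$ is an upper semicontinuous $\Gamma$-invariant function of
$x$, hence is bounded. A path from $x$ to this leaf crosses all the intermediate ones. So, for
$t\leq t'\leq Z^k(t)$, the leaves $F_t$ and $F_{t'}$ are at bounded Hausdorff distance, and a nearest point map
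between them is a quasi-isometry. The constants depend only on $k$. These maps are compatible up to bounded
error. They identify all the boundaries $\partial F_t$ with one $d$-sphere $S$, on which $\Gamma$ acts.

Let $f(t)\in S$ be the positive endpoint of the orbits in $F_t$, and let $e(\theta)\in S$ be the negative endpoint
of the orbit $\theta$. Both maps are equivariant.

\begin{proposition}
\label{pro:peano}
The map $f:\RR\to S$ is continuous and onto, and its fibers are discrete. It satisfies $f\circ z=f$ for every
homeomorphism $z$ of $\RR$ commuting with $\Gamma$. The map $\theta\mapsto(F(\theta),e(\theta))$ is a
homeomorphism from $Q$ onto the complement of the graph of $f$ in $\RR\times S$.
\end{proposition}

\begin{proof}
Two orbits in the same unstable leaf are asymptotic in the past, so $e$ is constant on unstable leaves. By
Lemma~\ref{le:gromov} and the local product structure, $(F,e)$ is an open embedding, and its image is the
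complement of the graph of $f$. This graph is therefore closed, and $f$ is continuous. Since unstable leaves are
closed in $Q$, we have $f(b(\theta))=e(\theta)$ if $b(\theta)$ is finite, and likewise for $a(\theta)$. So $f$ is onto.

The set $\{f\circ z=f\}$ is closed and invariant, so it is $\RR$ or empty. If it were empty, the graph of $f\circ z$
would be a closed invariant subset of $Q$ meeting each stable leaf exactly once. It would contain every orbit with
nontrivial stabilizer. This is impossible, because these orbits are dense in $Q$.

For the fibers we argue as in the proof in \cite{FMP} that Cannon--Thurston maps are finite-to-one. Let
$t_1,\dots,t_m$ be distinct points of $[0,Z(0)]$ with the same image, and pick $y_i\in F_{t_i}$. The positive
half-orbits of the $y_i$ have the same endpoint in $S$. So there are arbitrarily large times $s_i$ such that the
points $x_i=\phi^{s_i}y_i$ lie in a ball of $\wM$ whose radius does not depend on $m$. If $x_i$ and $x_j$ are
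$\delta$-close, then $F_{t_j}=F(u^ry_i)$ with $|r|\leq e^{-\lambda s_i}$. For $s_i$ large this forces $i=j$. The
$x_i$ are thus $\delta$-separated, and $m$ is bounded. We conclude with $f\circ Z=f$.
\end{proof}

In particular, $f$ factors through a finite-to-one map from the circle $\RR/Z$ onto $S$.

\subsection{The convergence property}

\begin{lemma}
\label{le:discrete}
If $\beta_k\in\Gamma$ converges pointwise to the identity on $Q$, then $\beta_k=1$ for large $k$.
\end{lemma}

\begin{proof}
Suppose that $\beta_k\neq1$ along a subsequence. Fix $x\in\wM$, and choose $t_k$ with $\beta_k\phi^{t_k}x\to x$. If
$t_k$ has a bounded subsequence, then some $\beta\neq1$ acts trivially on $Q$, against Remark~\ref{rk:periodic}. If
$t_k\to+\infty$, then $\beta_k\theta(y)\to\theta(x)$ for every $y\in W^{ss}(x)$, against the hypothesis. If
$t_k\to-\infty$, use the strong unstable leaf instead.
\end{proof}

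The next statement is the point where the situation differs from dimension three.

\begin{proposition}
\label{pro:convergence}
Every sequence in $\Gamma$ has a subsequence $(\gamma_k)$ such that one of the following holds:
\begin{enumerate}
\item[(a)] $\gamma_k^{-1}\gamma_{k+1}$ is central in $\Gamma$ for every $k$;
\item[(b)] there are $c,c'\in S$ such that $\gamma_k\to c$ locally uniformly on $S\setminus\{c'\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose integers $m_k$ such that $g_k=Z^{m_k}\circ\gamma_k$ maps $0$ into $[0,Z(0)]$. By Helly's theorem we may assume
that $g_k\to h$ and $g_k^{-1}\to h'$ pointwise on $\RR$, where $h$ and $h'$ are nondecreasing and commute with $Z$. A
jump of one of these maps is an interval on which the other is constant. Since $\gamma_k\circ f=f\circ g_k$, the
sequence $\gamma_k$ converges pointwise on $S$ to a map $H$ with $H\circ f=f\circ h$.

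\medskip
\textit{First case: neither $h$ nor $h'$ is constant on an interval.} Then $h$ is a homeomorphism, and the
convergence is locally uniform. Put $\kappa_k=\gamma_k^{-1}\gamma_{k+1}$. It tends to the identity uniformly on $S$. On
$\RR$ it is the product of a power of $Z$ by a homeomorphism tending to the identity. So, for each $\gamma\in\Gamma$, the
commutator $[\kappa_k,\gamma]$ tends to the identity on $\RR\times S\supset Q$. By Lemma~\ref{le:discrete} it is
eventually trivial. As $\Gamma$ is finitely generated, we get (a).

\medskip
\textit{Second case: one of them, say $h$, is constant on an interval $I_0$.} Let $c$ be the value of $f\circ h$ on $I_0$.
The set $h^{-1}(f^{-1}(c))$ is a locally finite union of points and intervals. Let $E$ be the countable set formed by its
boundary points and by the discontinuities of $h$. Since $d\geq2$, the set $S'=S\setminus f(E)$ is connected.

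Consider $\Omega=\{\eta\in S';\ H(\eta)=c\}$. It is nonempty, because $f(I_0)$ is uncountable. If $\eta_j\to\eta\in S'$, then,
by compactness of $\RR/Z$ and up to a subsequence, $\eta_j=f(t_j)$ with $t_j\to t\notin E$ and $f(t)=\eta$. Since $h$ is
continuous at $t$, we have $H(\eta_j)\to H(\eta)$, so $\Omega$ is closed in $S'$. If $\eta\in\Omega$, then $t$ is interior to
$h^{-1}(f^{-1}(c))$, so $H(\eta_j)=c$ for large $j$, and $\Omega$ is open in $S'$. Hence $\Omega=S'$.

Thus the monotone map $h$ sends all but countably many points into the closed discrete set $f^{-1}(c)$. It is therefore a step
function, and $\gamma_k\to c$ locally uniformly outside a finite subset $P$ of $S$. As $h$ commutes with $Z$, it has a jump, and
$h'$ is constant on an interval. The same argument gives $c'\in S$ and a finite set $P'$ such that $\gamma_k^{-1}\to c'$ outside $P'$.

Finally, let $\eta\neq c'$. Choose a closed ball $B$ around $\eta$ with $c'\notin B$ and $\partial B\cap P=\emptyset$. Choose
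$\xi\notin P'\cup\{c\}$, and a small ball $B'$ around $c$ with $\xi\notin B'$. For large $k$ we have $\gamma_k(\partial B)\subset B'$
and $\xi\notin\gamma_kB$. Since $S\setminus B'$ is connected, $\gamma_kB\subset B'$. This proves (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:skew}}
Let $\Theta$ be the space of triples of distinct points of $S$. In each leaf $F_t$, a triple has a center, well defined up to a
uniformly bounded error. Fix a compact set $K\subset\wM$ meeting every $\Gamma$-orbit. The leaves which meet $K$ are uniformly
quasi-isometric to $F_0$ under the nearest point maps. So the triples which have a center in $K$, in some leaf, lie in a compact
subset $\Theta_0$ of $\Theta$. In particular, $\Gamma$ acts cocompactly on $\Theta$.

Fix a triple, let $x_k$ be a center of it in the leaf $Z^k(0)$, and choose $\gamma_k$ with $\gamma_kx_k\in K$. The points
$\gamma_k(Z^k(0))$ are bounded, so we may assume that the $\gamma_k$ are pairwise distinct. The images of the triple stay in $\Theta_0$,
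which excludes alternative (b) of Proposition~\ref{pro:convergence}. Hence the center of $\Gamma$ is not trivial.

Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on $S$. By Proposition~\ref{pro:peano}, it contains the center. It acts freely on
$\RR$, since a nontrivial element preserving a leaf acts nontrivially on its boundary. It preserves the fibers of $f$, which are closed and
discrete. So $\Gamma_0$ is infinite cyclic. Its generator $\zeta$ which moves points to the right is preserved by conjugation. Thus
$\Gamma_0=\langle\zeta\rangle$ is the center, and (1) is proved.

By Proposition~\ref{pro:convergence}, every sequence of distinct elements of $\bar\Gamma=\Gamma/\Gamma_0$ has a subsequence satisfying (b).
So $\bar\Gamma$ acts on $S$ as a convergence group, and cocompactly on $\Theta$. By Bowditch's theorem \cite{bowditch98}, a group with such an
action on a perfect compact metric space is word hyperbolic, and the space is equivariantly homeomorphic to its boundary. This proves (2).
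Items (3) and (4) are then contained in Proposition~\ref{pro:peano}. \qed

\medskip
Cannon's conjecture, of which a proof is given in the preprint \cite{cannon}, states that a hyperbolic group whose boundary is a $2$-sphere acts
properly and cocompactly by isometries on $\HH^3$. It is used only in the next statement.

\begin{corollary}
\label{cor:four}
Granting Cannon's conjecture, every skew Anosov flow on a closed $4$-manifold is finitely covered by a flow which is orbit equivalent to one of
the flows of Example~\ref{ex:CT}.
\end{corollary}

\begin{proof}
The group $\bar\Gamma$ acts faithfully on its boundary, so it is a uniform lattice of isometries of $\HH^3$. After a finite covering it is the
fundamental group of a closed hyperbolic manifold. It acts minimally on the circle $\cL/\langle\zeta\rangle$. With the map $f$, these data define a
flow as in Example~\ref{ex:CT}, on the manifold $(\HH^3\times\cL)/\Gamma$. Its orbit space is $Q$, with the same action of $\Gamma$. We conclude by a
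classical argument \cite{ghys84,barbot}: a partition of unity gives an equivariant map $\wM\to\HH^3\times\cL$ over the identity of $Q$, this map is
proper, and averaging it over long orbit segments makes it a homeomorphism.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

In dimension three, Anosov flows fall into three classes: suspensions, skew flows, and flows whose leaf space is not Hausdorff
\cite{barbot,fenley94}. In higher dimensions, Theorem~\ref{thm:main} recognizes the first class from the periodic orbits alone, and
Theorem~\ref{thm:skew} shows that the second one is much more rigid than in dimension three. In particular, a skew flow can exist in dimension $n$
only if some hyperbolic group has boundary $\SS^{n-2}$ filled by an equivariant curve.

Two kinds of flows escape our description: those whose leaf space is not Hausdorff, and those whose leaf space is a line which is covered by some
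unstable leaves but not by all. By Theorem~\ref{thm:lozenge}, they would have periodic lozenges. We know no example of either kind in dimension
$n\geq4$, but we have not been able to exclude them. Nor do we prove that the exponent in Theorem~\ref{thm:regular} is optimal. It is the ratio
between the rates of contraction and expansion of a volume preserving flow which is conformal on $E^{ss}$.

We propose the following replacement for the Verjovsky conjecture.

\medskip
\noindent\textbf{Conjecture.}
\textit{A codimension one Anosov flow on a closed manifold of dimension at least four is either orbit equivalent to a suspension, or skew.}

\end{document}
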